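\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\var}{\operatorname{Var}}

\begin{document}

\title[Percolation of toral eigenfunctions]{The percolation transition for toral eigenfunctions and arithmetic random waves}
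\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the global connectivity of the excursion sets of Laplace eigenfunctions on the square torus. For a density one sequence of energies we show that every eigenfunction with small Fourier coefficients has a percolation transition at level zero. Below it, all components have diameter only slightly above the Planck scale. Above it, there is a unique giant component. If the Fourier mass is also equidistributed, the area of the giant converges to the percolation density of Berry's random plane wave, even in shrinking discs. The results are deterministic, and they establish the transition for arithmetic random waves. The main ingredients are bounds for spectral quasi-correlations of unbounded length and the universal chord theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Percolation of Laplace eigenfunctions}

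Let $f$ be a real, $L^2$-normalised Laplace eigenfunction of high energy on a compact surface. Berry \cite{Be} proposed that a generic such function resembles, on the scale of its wavelength (the Planck scale), the \emph{random plane wave} $\Psi$. This is the centred stationary Gaussian field on $\R^2$ with covariance $J_0(|x|)$. Bogomolny and Schmit \cite{BS1,BS2} argued further that the level sets of such waves behave like planar percolation, with zero as the critical level. Away from criticality this predicts that, for each $\ell>0$, the set $\{f\le-\ell\}$ has only small components, while $\{f\le\ell\}$ has a single giant component.

For $\Psi$ itself the transition was proved by Muirhead, Rivera and Vanneuville \cite{MRV}. They showed that for $\ell>0$ the set $\{\Psi\le\ell\}$ almost surely has a unique unbounded component, so that
\[
\theta(\ell):=\Pb\big(0\text{ lies in an unbounded component of }\{\Psi\le\ell\}\big)>0.
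\]
They also showed that for $\ell,a>0$ there is $c>0$ such that, for $r\ge1$,
\begin{equation}\label{eq:MRV}
\Pb\big(\{\Psi\ge\ell\}\text{ crosses }[0,r]\times[0,ar]\text{ from left to right}\big)\ll_{\ell,a}e^{-c\sqrt{\log r}}.
\end{equation}
On a compact surface, Muirhead and Wigman \cite{MW} obtained the existence, uniqueness and volume of the giant for random spherical harmonics. Our purpose is to settle the problem on the torus, at generic energies. There we are able to treat individual eigenfunctions as well as random ones.

\subsection{Toral eigenfunctions and arithmetic random waves}

Let $S$ be the set of positive integers that are sums of two squares. For $n\in S$ put
\[
\Ec_n=\{\lambda\in\Z^2:|\lambda|^2=n\},\qquad N=|\Ec_n|,\qquad e(t)=e^{2\pi it}.
\]
The real eigenfunctions on $\Tb^2=\R^2/\Z^2$ with eigenvalue $4\pi^2n$ are the non-zero functions
\begin{equation}\label{eq:f}
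f(x)=\sum_{\lambda\in\Ec_n}c_\lambda e(\langle\lambda,x\rangle),\qquad c_{-\lambda}=\overline{c_\lambda}.
\end{equation}
We write $\|c\|_\infty=\max|c_\lambda|$, and call $f$ \emph{normalised} if $\sum|c_\lambda|^2=1$. For normalised $f$ let
\[
\disc(f)=\sup_J\bigg|\sum_{\lambda/\sqrt n\in J}|c_\lambda|^2-\frac{|J|}{2\pi}\bigg|,
\]
where $J$ runs over the arcs of the unit circle. Note that $\|c\|_\infty^2\le\disc(f)$. The \emph{arithmetic random wave} $T_n$ \cite{ORW,KKW} is obtained by taking $c_\lambda=a_\lambda/\sqrt N$, where the $a_\lambda$ are standard complex Gaussians, independent apart from the relation $a_{-\lambda}=\overline{a_\lambda}$.

By Landau's theorem, $|S\cap[1,X]|$ is asymptotic to a constant times $X/\sqrt{\log X}$. Along a subsequence of density one in $S$ we have
\begin{equation}\label{eq:generic}
N=(\log n)^{\frac12\log2+o(1)},\qquad \disc(f)\le(\log n)^{-1/5}\quad\text{if all }|c_\lambda|=N^{-1/2};
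\end{equation}
the second estimate is due to Erd\H{o}s and Hall \cite{EH}.

Bourgain \cite{Bo} and Buckley and Wigman \cite{BW} showed that, for generic $n$, eigenfunctions with flat and equidistributed coefficients look like $\Psi$ near a typical point. Local information of this kind cannot exclude a long component of negligible area, nor can it join the large local components into one. The Gaussian methods of \cite{BeMuW,MRV,MW} pass from local to global by using the decay of correlations. The covariance of $T_n$ does not decay: it returns close to $1$ slightly above the Planck scale \cite{TL}. As far as we know, it was open whether the components of $\{T_n\le-\ell\}$ have diameter $o(1)$, and whether $\{T_n\le\ell\}$ has a giant, for any fixed $\ell>0$.

\subsection{Statement of the main results}

Put
\[
s_n=n^{-1/2}\exp\big((\log n)^{3/5}\big)=n^{-1/2+o(1)}.
\]
Our first result applies to every eigenfunction of a generic energy.

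\begin{theorem}\label{thm:transition}
There is a sequence $S'\subseteq S$ of density one such that the following hold for every $n\in S'$, every eigenfunction \eqref{eq:f}, and every level
\begin{equation}\label{eq:level}
\ell\ge(\log\log n)^2\,\|c\|_\infty.
\end{equation}
\begin{enumerate}
\item Every component of $\{f\le-\ell\}$, and every component of $\{f\ge\ell\}$, has diameter less than $s_n$.
\item The set $\{f\le\ell\}$ has exactly one component $\Gc_\ell(f)$ of diameter at least $s_n$. It meets every disc of radius $s_n$.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:level} is sharp up to the factor $(\log\log n)^2$. Indeed, $f(x)=2\cos(2\pi\langle\lambda,x\rangle)$ equals $2\|c\|_\infty$ along a closed geodesic.

Our second result determines the area of the giant. We identify subsets of $\Tb^2$ with periodic subsets of $\R^2$, and write $|\cdot|$ for area.

\begin{theorem}\label{thm:area}
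Fix $\kappa>0$ and $\ell>0$. As $n\to\infty$ along $S'$,
\[
\frac{|\Gc_\ell(f)\cap B|}{|B|}\longrightarrow\theta(\ell),
\]
uniformly over all normalised eigenfunctions \eqref{eq:f} with $\disc(f)\le(\log n)^{-\kappa}$ and all discs $B\subseteq\R^2$ of radius at least $s_n$. In particular, the area of $\Gc_\ell(f)$ in $\Tb^2$ tends to $\theta(\ell)$.
\end{theorem}

By \eqref{eq:generic}, for generic $n$ both theorems apply to the explicit eigenfunction $N^{-1/2}\sum_\lambda e(\langle\lambda,x\rangle)$, and to every eigenfunction obtained from it by changing the phases. They also apply to arithmetic random waves.

\begin{corollary}\label{cor:ARW}
The following hold along a sequence of density one in $S$.
\begin{enumerate}
\item Fix $\epsilon>0$. For large $n$, with probability at least $1-Ne^{-N^\epsilon}$, both conclusions of Theorem \ref{thm:transition} hold for $T_n$ simultaneously at all levels $\ell\ge N^{-1/2+\epsilon}$.
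\item For each $\ell>0$, the area of $\Gc_\ell(T_n)$ converges in probability to $\theta(\ell)$.
\end{enumerate}
\end{corollary}

We make no claim about the critical level $\ell=0$ or about the energies outside $S'$, and we do not expect the scale $s_n$ to be optimal.

\subsection{Long spectral quasi-correlations}\label{sec:qc}

A \emph{quasi-correlation} of length $l$ is a sum of $l$ points of $\Ec_n$ that is non-zero but much shorter than $\sqrt n$. Benatar, Marinucci and Wigman \cite{BMW} proved that, for fixed $l$ and $\delta>0$, a generic circle has no such sum of size at most $n^{1/2-\delta}$. They used this to study the nodal length in shrinking discs. We need a version for sums that may involve every point of $\Ec_n$, and we also need to know when two such sums can be almost parallel.

Identify $\Z^2$ with $\Z[i]$. Small prime factors of $n$ create exact relations. For example, $\lambda=(2+i)\eta$ and $\lambda'=(2-i)\eta$ satisfy $2\lambda-i\lambda-2\lambda'-i\lambda'=0$. We therefore divide $\Ec_n$ into small blocks which contain these relations.

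Let $X$ be the power of $2$ with $X<n\le2X$, and set, for the rest of the paper,
\[
L=\log X,\qquad H=\lfloor L^5\rfloor,\qquad y=\exp\big((\log L)^4\big).
\]
Fix one Gaussian prime of norm $q$ for each prime $q\equiv1\pmod4$. Write $n=n_0q_1\cdots q_\nu$, where $q_1\le\dots\le q_\nu$ are the prime factors of $n$ that exceed $y$ and are $1$ modulo $4$. Let $\pi_j$ be the chosen Gaussian prime of norm $q_j$. If the $q_j$ are distinct, unique factorisation partitions $\Ec_n$ into the \emph{blocks}
\[
\Ec^I=\eta_I\,\Ec_{n_0},\qquad \eta_I=\prod_{j\in I}\pi_j\prod_{j\notin I}\overline{\pi_j},\qquad I\subseteq\{1,\dots,\nu\},
\]
each of size $N_0=|\Ec_{n_0}|$.

\begin{definition}
An integer vector $m=(m_\lambda)_{\lambda\in\Ec_n}$ is \emph{admissible} if all $|m_\lambda|\le H$. It is \emph{odd} or \emph{even} according to the parity of $\sum_\lambda m_\lambda$. We write
\[
\sigma(m)=\sum_{\lambda\in\Ec_n}m_\lambda\lambda,\qquad
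\sigma_I(m)=\sum_{\lambda\in\Ec^I}m_\lambda\lambda,\qquad
\supp m=\{I:\sigma_I(m)\ne0\}.
\]
\end{definition}

If $2^a$ exactly divides $n$, then each $\lambda/(1+i)^a$ is a Gaussian integer congruent to $1$ modulo $1+i$. Hence
\begin{equation}\label{eq:odd}
\sigma(m)\ne0\quad\text{whenever $m$ is odd.}
\end{equation}

\begin{theorem}\label{thm:qc}
There is a sequence $S'\subseteq S$ of density one such that, for $n\in S'$, the $q_j$ are distinct,
\begin{equation}\label{eq:sizes}
N_0\le(\log L)^{3/2},\qquad N\le L^{0.37},
\end{equation}
and the following hold for all admissible $m$ and $m'$.
\begin{enumerate}
\item[(a)] If $\supp m$ has $l\ge1$ elements, then $|\sigma(m)|\ge\sqrt n\exp(-l(\log L)^6)$.
\item[(b)] If $m$ is odd and $|\det(\sigma(m),\sigma(m'))|<n\exp(-L^{0.58})$, then $\supp m'$ is either empty or equal to $\supp m$.
\end{enumerate}
\end{theorem}

The sequence in Theorems \ref{thm:transition} and \ref{thm:area} is this one, with finitely many terms removed. Throughout, $n$ is assumed to be large.

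\section{Discussion}

\subsection{A model problem}\label{sec:model}

The mechanism behind Theorem \ref{thm:transition} is easiest to see for a quasi-periodic function
\[
g(x)=\sum_{j=1}^d a_j\cos(\langle\xi_j,x\rangle+\varphi_j),\qquad x\in\R^2,
\]
where the numbers $\det(\xi_i,\xi_j)$, $i<j$, are linearly independent over $\mathbb Q$. We use the universal chord theorem of L\'evy, in the form proved by Hopf \cite{Ho}.

\begin{theorem}[Universal chord theorem]\label{thm:chord}
If a compact connected subset of the plane contains two points differing by a vector $z$, then for every integer $k\ge1$ it contains two points differing by $z/k$.
\end{theorem}

Let $\ell>\max|a_j|$, and let $U$ be the open set of $z$ with $\sup_x|g(x)+g(x+z)|<2\ell$. For any direction $v$, the hypothesis forces all integer relations among the numbers $\langle\xi_j,v\rangle$ to be proportional. After deleting one suitable frequency there are no relations left. By Kronecker's theorem, some translation along $v$ then almost reverses the sign of all the remaining terms. So $U$ meets every ray from the origin.

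By compactness, each ray contains an interval in $U$ whose length is bounded below and whose distance from the origin is bounded above. Every sufficiently long $z$ therefore has a fraction $z/k$ in $U$. Two points of $\{g>\ell\}$ cannot differ by an element of $U$, so Theorem \ref{thm:chord} bounds the diameter of every path in $\{g>\ell\}$.

Lattice points on a circle are far from satisfying the hypothesis on determinants. For instance, all the sums $\lambda+\overline\lambda$ are parallel. Only odd relations obstruct a change of sign, however, and Theorem \ref{thm:qc}(b) shows that these all disappear once a single block is deleted.

\subsection{Relation to earlier work}

The idea of controlling short sums of lattice points through the angles of the Gaussian prime factors of $n$, by counting Gaussian integers in thin sectors, comes from \cite{BMW}. Sartori \cite{Sa2} reached logarithmic scales for sums of fixed length. Like \cite{Sa2}, we expose one prime at a time, a device that goes back to Bombieri and Bourgain \cite{BB}. What is new in Theorem \ref{thm:qc} is the uniformity in the length, and part (b).

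Replacing a spatial average by an average over random phases is Bourgain's de-randomisation \cite{Bo,BW}. It was combined with quasi-correlation bounds to reach small discs in \cite{Sa1}. We apply it to a functional that depends on the eigenfunction on the whole torus.

Thomassey and Lachi\`eze-Rey \cite{TL} obtained almost periods of $T_n$ from Dirichlet's theorem. We need translations that reverse the sign and point in a prescribed direction, and the pigeonhole principle does not supply these. The level lines of quasi-periodic functions are the subject of Novikov's problem, surveyed in \cite{DMN}. The closest result there known to us is that of Maltsev \cite{Ma}, who confined the unbounded level lines to a single level for functions with dihedral symmetry. We assume no symmetry.

Two standard probabilistic ideas are also used. One is the passage from a spectral gap to concentration, due to Gromov and Milman \cite{GM}. The other is a multi-scale argument in which the level is raised slightly at each step; see \cite{Mu} for the use of Gaussian isoperimetry in that setting.

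\subsection{Outline of the proofs}

In \S\ref{sec:transition} we carry out the argument of \S\ref{sec:model} quantitatively and prove Theorem \ref{thm:transition}, assuming Theorem \ref{thm:qc}.

Theorem \ref{thm:area} is proved in \S\ref{sec:area}. A Gaussian comparison, given in Appendix \ref{apx}, describes $f$ on discs whose radius, measured in wavelengths, is a small power of $L$. Theorem \ref{thm:transition} takes over only at about $\exp(L^{3/5})$ wavelengths. We must show that circuits of $\{f>\ell\}$ of intermediate size enclose little area. Theorem \ref{thm:qc}(a) implies that any two sets of phases that are not too unlikely can be almost matched by a short translation. If intermediate circuits were common, this would produce a positive and a negative circuit that are forced to cross.

Theorem \ref{thm:qc} is proved in \S\ref{sec:arith}, independently of the other sections.

\section{Proof of Theorem \ref{thm:transition}: the phase transition}\label{sec:transition}

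\subsection{Sign-reversing translations in every direction}

Put $D=n^{-1/2}\exp(3L^{0.58})$.

\begin{proposition}\label{prop:anti}
Let $n\in S'$ and let $v\in\R^2$ be a unit vector. There are a block $\Ec^I$ and a number $t\in[0,D]$ such that
\[
\sum_{\lambda\in\Ec_n\setminus\Ec^I}\big|1+e(t\langle\lambda,v\rangle)\big|^2\le L^{-4}.
\]
\end{proposition}

\begin{proof}
Call an admissible $m$ \emph{resonant} if $|\langle\sigma(m),v\rangle|\le\sqrt n\exp(-2L^{0.58})$. Since $|\sigma(m)|\le NH\sqrt n\le L^6\sqrt n$, any two resonant vectors satisfy
\[
|\det(\sigma(m),\sigma(m'))|\le2L^6n\exp(-2L^{0.58})<n\exp(-L^{0.58}).
\]
We claim that there is an $I$ such that every resonant vector vanishing on $\Ec^I$ is even. If no resonant vector is odd, any $I$ will do. Otherwise take an odd resonant $m$ and choose $I\in\supp m$, which is non-empty by \eqref{eq:odd}. A resonant $m'$ vanishing on $\Ec^I$ has $\supp m'\ne\supp m$. By Theorem \ref{thm:qc}(b) its support is empty. Hence $\sigma(m')=0$, and $m'$ is even by \eqref{eq:odd}.

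With this choice of $I$, use the identity $\sin^{2H}(\pi u)=\sum_{|k|\le H}(-1)^k4^{-H}\binom{2H}{H+k}e(ku)$ to expand
\[
K(t):=\prod_{\lambda\in\Ec_n\setminus\Ec^I}\sin^{2H}(\pi t\langle\lambda,v\rangle)
=\sum_m(-1)^{\sum_\lambda m_\lambda}\,h_m\,e(t\langle\sigma(m),v\rangle).
\]
Here $m$ runs over the admissible vectors vanishing on $\Ec^I$, and
\[
h_m\ge0,\qquad\sum_mh_m=1,\qquad h_0\ge(2H+1)^{-N}\ge\exp(-L^{0.38}).
\]
Integrate $K$ against the probability density $D^{-1}(1-|t|/D)_+$, whose Fourier transform is $(\sin(\pi D\xi)/\pi D\xi)^2\ge0$. The resonant terms are even, so they are non-negative, and together they contribute at least $h_0$. The other terms contribute at most $\exp(-2L^{0.58})$ in absolute value. As $K$ is an even function, there is $t\in[0,D]$ with $K(t)\ge h_0/2$.

Finally, $\sin^2(\pi u)\le\exp(-\cos^2(\pi u))$ and $|1+e(u)|^2=4\cos^2(\pi u)$. So the sum in the statement is at most $4H^{-1}\log(2/h_0)\le L^{-4}$.
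\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{thm:transition} assuming Theorem \ref{thm:qc}]
The excursion sets of a trigonometric polynomial are semi-algebraic subsets of the torus. They have finitely many components, each of which is path connected and is the projection of a component of the lifted set. We may therefore work in $\R^2$. Put $s=s_n/100$.

Suppose that a path in $\{f\ge\ell\}$ contains two points differing by $z$, with $|z|\ge s$. Apply Proposition \ref{prop:anti} with $v=z/|z|$. By the Cauchy--Schwarz inequality, for all $x$,
\begin{equation}\label{eq:anti}
|f(x)+f(x+tv)|\le\big(2N_0+\sqrt NL^{-2}\big)\|c\|_\infty.
\end{equation}
There is an integer $k\ge1$ with
\[
|z/k-tv|\le D^2/|z|\ll n^{-1/2}\exp(6L^{0.58}-L^{0.6}).
\]
Indeed, take $k=\lceil|z|/t\rceil$ if $t>0$, and take $k$ large if $t=0$. By Theorem \ref{thm:chord} the path contains two points $x$ and $x+z/k$. Using $|\nabla f|\le2\pi\sqrt n\,N\|c\|_\infty$ together with \eqref{eq:anti}, we obtain
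\[
2\ell\le f(x)+f(x+z/k)\le(2N_0+1)\|c\|_\infty.
\]
This contradicts \eqref{eq:level} and \eqref{eq:sizes}. So all components of $\{f\ge\ell\}$ have diameter at most $s$. The same applies to $-f$, which proves (1).

For (2), tile the plane by squares of side $2s$, and consider a rectangle made of three consecutive squares. The set $\{f>\ell\}$ cannot cross it in the short direction. By planar duality, $\{f\le\ell\}$ crosses it in the long direction. The crossings of a horizontal and a vertical rectangle that share a square must meet, so all these crossings lie in one component. That component meets every square and contains a circuit around it, inside the concentric square of side $6s$. Every other component therefore has diameter at most $9s<s_n$.
\end{proof}

The proof also shows that the lift of $\Gc_\ell(f)$ is the unique unbounded component of $\{f\le\ell\}\subseteq\R^2$.

\section{Proof of Theorem \ref{thm:area}: the area of the giant}\label{sec:area}

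In this section and in Appendix \ref{apx}, $n\in S'$ and $f$ is normalised with $\disc(f)\le L^{-\kappa}$. We may assume that $\kappa<1$. Implied constants may depend on $\kappa$, $\ell$ and other fixed parameters, but not on $f$. We write $B(x,r)$ for the disc of radius $r$ about $x$, and $B(r)=B(0,r)$. Put
\[
R=L^{\kappa/100},\qquad\beta=\kappa/2000,\qquad\rho=\exp(L^\beta).
\]
The block weights $w_I=\sum_{\lambda\in\Ec^I}|c_\lambda|$ satisfy
\begin{equation}\label{eq:weights}
\max_Iw_I\le N_0L^{-\kappa/2},\qquad\sum_Iw_I^2\le N_0.
\end{equation}

\subsection{Preliminaries}

For a continuous function $g$ on $\R^2$ define
\[
\tau_r(g)=\inf\Big\{\max_\gamma g:\ \gamma\text{ is a path from $0$ to }\partial B(r)\Big\},\qquad\tau(g)=\sup_r\tau_r(g).
\]
Both are $1$-Lipschitz for the supremum norm, and $\tau_r$ depends only on the restriction of $g$ to $B(r)$. By compactness, $\tau_r(g)\le\ell$ if and only if $0$ lies in a component of $\{g\le\ell\}$ that reaches $\partial B(r)$. Thus $\tau(g)\le\ell$ if and only if that component is unbounded, and $\theta(\ell)=\Pb(\tau(\Psi)\le\ell)$.

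We use Zoretti's theorem \cite[Ch.~VI]{Wh} in the following form: a bounded component of $\{g\le\ell\}$ is surrounded by a Jordan curve in $\{g>\ell\}$, which may be taken arbitrarily close to it.

Let $\phi=(\phi_I)_I$ be uniformly distributed on $\Gb=(\Tb^2)^{2^\nu}$, and define the random function
\[
F_\phi(x)=\sum_I\sum_{\alpha\in\Ec_{n_0}}c_{\alpha\eta_I}\,e(\langle\alpha,\phi_I\rangle)\exp\big(i\langle\alpha\eta_I,x\rangle/\sqrt n\big),\qquad x\in\R^2.
\]
The inner sums are real, independent, centred and bounded by $w_I$. We record three further properties.
\begin{itemize}
\item Translating $F_\phi$ by $x$ adds $\overline{\eta_I}x/(2\pi\sqrt n)$ to each $\phi_I$. So $F_\phi$ is stationary.
\item If $2^a$ exactly divides $n$, adding $(1+i)/(2(1-i)^a)$ to each $\phi_I$ changes the sign of every term. So $-F_\phi$ has the same law as $F_\phi$.
\item Each $F_\phi$ is a dilate of an eigenfunction with the same $|c_\lambda|$ as $f$. By Theorem \ref{thm:transition}, for fixed $\ell>0$ and every $\phi$, all components of $\{F_\phi>\ell\}$ have diameter $O(\exp(L^{3/5}))$.
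\end{itemize}

The next lemma contains what we need about small scales. It is proved in Appendix \ref{apx}.

\begin{lemma}\label{lem:small}
The function $\theta$ is continuous on $(0,\infty)$. Moreover, for each fixed $\ell>0$:
\begin{enumerate}
\item $\Pb(\tau_R(F_\phi)\le\ell)\to\theta(\ell)$;
\item the probability that $B(101\rho)$ meets a component of $\{F_\phi>\ell\}$ of diameter at least $R$ tends to zero.
\end{enumerate}
\end{lemma}

\subsection{De-randomisation of global functionals}

For $x_0\in\R^2$ write $f_{x_0}(x)=f(x_0+x/(2\pi\sqrt n))$. The characters of $\Gb$ are $\phi\mapsto e(\sum_I\langle b_I,\phi_I\rangle)$ with $b_I\in\Z[i]$. Call the frequency $b=(b_I)_I$ \emph{admissible} if there is an admissible $m$ with $b_I\eta_I=\sigma_I(m)$ for all $I$.

\begin{lemma}\label{lem:derand}
Let $u$ be a $[0,1]$-valued function on the bounded continuous functions on $\R^2$, with Lipschitz constant $O(1)$ for the supremum norm.
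\begin{enumerate}
\item The function $\phi\mapsto u(F_\phi)$ is uniformly within $O(L^{-2})$ of a trigonometric polynomial with admissible frequencies.
\item For every disc $B$ of radius at least $s_n$,
\[
\frac1{|B|}\int_Bu(f_{x_0})\,dx_0=\E\,u(F_\phi)+O(L^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\omega\in(\R/\Z)^{\Ec_n}$ let
\[
F^\omega(x)=\operatorname{Re}\sum_\lambda c_\lambda e(\omega_\lambda)\exp(i\langle\lambda,x\rangle/\sqrt n).
\]
Convolve $\omega\mapsto u(F^\omega)$ in each coordinate with the probability density proportional to $\cos^{2H}(\pi\omega_\lambda)$. This density has first absolute moment $O(H^{-1/2})$, so the function changes by $O(H^{-1/2}\sum|c_\lambda|)=O(L^{-2})$. Hence
\[
u(F^\omega)=\sum_{m\text{ admissible}}u_m\,e(m\cdot\omega)+O(L^{-2}),\qquad|u_m|\le1.
\]
Setting $\omega_{\alpha\eta_I}=\langle\alpha,\phi_I\rangle$ gives (1). It also shows that $\E\,u(F_\phi)$ is, up to $O(L^{-2})$, the sum of the $u_m$ with $\supp m=\varnothing$.

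Setting $\omega_\lambda=\langle\lambda,x_0\rangle$ instead gives $F^\omega=f_{x_0}$ and $e(m\cdot\omega)=e(\langle\sigma(m),x_0\rangle)$. If $\supp m=\varnothing$, this character equals $1$. Otherwise, by Theorem \ref{thm:qc}(a) with $l\le N$, its mean over $B$ is
\[
O\big((s_n|\sigma(m)|)^{-1}\big)=O\big(\exp(L^{0.38}-L^{0.6})\big).
\]
There are at most $\exp(L^{0.38})$ admissible vectors, so (2) follows.
\end{proof}

\subsection{Matching two sets of phases by a short translation}

\begin{proposition}\label{prop:match}
Fix $0<\epsilon\le1$. Let $n$ be large, and let $A,A'\subseteq\Gb$ each have probability at least $1/L$. Then there are $\phi\in A$, $\psi\in A'$ and $|x|\le\rho$ such that
\[
\|F_\phi(\cdot+x)-F_\psi\|_\infty\le\epsilon.
\]
\end{proposition}

\begin{proof}
For bounded continuous $g$ set
\[
T(g)=\inf_{\phi\in A,\ x\in\R^2}\Big(\|F_\phi(\cdot+x)-g\|_\infty+|x|/\rho\Big).
\]
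This function is $1$-Lipschitz, and $|T(g(\cdot+x))-T(g)|\le|x|/\rho$. We also write $T$ for the random variable $T(F_\phi)$, and let $M$ be its median. We have $T=0$ on $A$, and if the proposition fails then $T\ge\epsilon$ on $A'$. It therefore suffices to prove that
\begin{equation}\label{eq:conc}
\Pb(|T-M|\ge\epsilon/2)\ll L^{-2}.
\end{equation}
We treat the upper tail. The same argument applied to $-T$ gives the lower tail.

Let $J=\lceil6/\beta\rceil$, $\delta=\epsilon/(4J)$ and $p_j=\Pb(T\ge M+2j\delta)$. Fix $0\le j<J$. Let $u=\chi(T)$, where $\chi$ equals $0$ up to $M+(2j+1)\delta$, equals $1$ from $M+(2j+2)\delta$ onwards, and is linear in between. Then
\[
\var u\ge\Pb(u=0)\,\Pb(u=1)\ge p_{j+1}/2.
\]
On the other hand, $\var u=\sum_{b\ne0}|\widehat u(b)|^2$. Put $k=L^{\beta/2}$, and cover the non-zero frequencies by three classes.

\emph{Frequencies that are not admissible.} These contribute $O(L^{-4})$, by Lemma \ref{lem:derand}(1).

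\emph{Admissible frequencies with at most $k$ non-zero entries.} For these, Theorem \ref{thm:qc}(a) shows that $\sigma=\sum_Ib_I\eta_I$ satisfies
\[
|\sigma|/\sqrt n\ge\exp(-k(\log L)^6)\ge\rho^{-1/3}.
\]
Let $\bar u$ be the average of $u$ over the translations by $x\in B(\sqrt\rho)$. Then $|u-\bar u|\ll\rho^{-1/2}$. The averaging multiplies $\widehat u(b)$ by the mean of $\exp(i\langle\sigma,x\rangle/\sqrt n)$ over $B(\sqrt\rho)$, which is $O(\rho^{-1/6})$. So this class contributes at most $4\E|u-\bar u|^2\ll\rho^{-1}$.

\emph{Frequencies with more than $k$ non-zero entries.} Let $\E_I$ denote integration in $\phi_I$ alone. By Parseval's identity, this class contributes at most $k^{-1}\sum_I\E|u-\E_Iu|^2$. Changing $\phi_I$ changes $T$ by at most $2w_I$, and $2w_I\le\delta$ by \eqref{eq:weights}. Hence $|u-\E_Iu|\le2w_I/\delta$, and this difference vanishes unless $T\ge M+2j\delta$. By \eqref{eq:weights} the contribution is $O(N_0k^{-1}p_j)$.

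Altogether, $p_{j+1}\le L^{-\beta/3}p_j+L^{-3}$ for large $n$. Iterating gives $p_J\ll L^{-2}$, which is the upper tail in \eqref{eq:conc}.
\end{proof}

\subsection{Circuits of intermediate size}

The \emph{filling} of a bounded connected open set $U\subseteq\R^2$ is the union $\Omega$ of $U$ and the bounded components of its complement. It is open and connected, and $\partial\Omega\subseteq\partial U$. If two such sets $U$ and $U'$ are disjoint, each lies in a single component of the complement of the other. Their fillings are therefore disjoint or nested.

\begin{proposition}\label{prop:holes}
For fixed $\ell>0$, the probability that $0$ lies in the filling of a component of $\{F_\phi>\ell\}$ of diameter at least $R$ tends to zero.
\end{proposition}

\begin{proof}
We start with an averaging principle. Let $\Fc$ be the family of those fillings of components of $\{F_\phi>\ell\}$ that have some translation-invariant property. Suppose that a subset $\Omega^\sharp\subseteq\Omega$ with $|\Omega^\sharp|\ge a|\Omega|$ is assigned to each $\Omega\in\Fc$, by a rule that commutes with translations. Then
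\begin{equation}\label{eq:transport}
\Pb\Big(0\in\bigcup_{\Omega\in\Fc}\Omega^\sharp\Big)\ge a\,\Pb\Big(0\in\bigcup_{\Omega\in\Fc}\Omega\Big).
\end{equation}
Indeed, by stationarity each probability is the expected density of the periodic set in question. There are finitely many fillings modulo periods, and the maximal members of $\Fc$ are disjoint and have the same union as $\Fc$. So the inequality holds between the densities for every $\phi$.

For a filling $\Omega$ let $\Omega^\circ=\{x:B(x,100\rho)\subseteq\Omega\}$. Call $\Omega$ \emph{thick} if $|\Omega^\circ|\ge0.99|\Omega|$.

First let $\Fc$ consist of the fillings of diameter at least $R$ that are not thick, and take $\Omega^\sharp=\Omega\setminus\Omega^\circ$. If $0\in\Omega^\sharp$, then $B(101\rho)$ meets the component whose filling is $\Omega$. By \eqref{eq:transport} with $a=0.01$, and Lemma \ref{lem:small}(2), these fillings contain $0$ with probability $o(1)$.

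Now let $\Fc_j$ consist of the thick fillings with $(3/2)^j\le|\Omega|<(3/2)^{j+1}$. A thick filling has area at least $1$ and diameter $O(\exp(L^{3/5}))$, so only $O(L^{3/5})$ values of $j$ occur. It is therefore enough to show that, for every $j$,
\begin{equation}\label{eq:class}
\Pb\Big(0\in\bigcup_{\Omega\in\Fc_j}\Omega\Big)<\frac4L.
\end{equation}

Let $a_\Omega(x)$ be the proportion of the area of $\Omega$ lying to the left of the vertical line through $x$. If $V$ is a vertical strip of width $\rho$, then $\Omega$ contains $100$ disjoint horizontal translates of $\Omega^\circ\cap V$. For thick $\Omega$ this gives $|\Omega\cap V|\le|\Omega|/50$, and so
\begin{equation}\label{eq:stable}
|a_\Omega(x)-a_\Omega(0)|\le1/50\qquad\text{for }|x|\le\rho.
\end{equation}
Also, for thick $\Omega$, each of the sets $\{x\in\Omega^\circ:a_\Omega(x)\le1/3\}$ and $\{x\in\Omega^\circ:a_\Omega(x)\ge2/3\}$ has area at least $(1/3-0.01)|\Omega|\ge|\Omega|/4$.

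Suppose that \eqref{eq:class} fails. Let $A$ be the set of $\phi$ for which some $\Omega\in\Fc_j$ has $0\in\Omega^\circ$ and $a_\Omega(0)\le1/3$. Define $A'$ in the same way, but with $-F_\phi$ in place of $F_\phi$ and with the condition $a_\Omega(0)\ge2/3$. By \eqref{eq:transport} and the symmetry of the law of $F_\phi$, both sets have probability at least $1/L$.

Take $\phi$, $\psi$ and $x$ from Proposition \ref{prop:match} with $\epsilon=\min(\ell,1)$. Let $U\subseteq\{F_\phi>\ell\}$ and $U'\subseteq\{F_\psi<-\ell\}$ be the corresponding components, with fillings $\Omega$ and $\Omega'$. Then $F_\psi>0$ on $U-x$, so $U-x$ and $U'$ are disjoint. Their fillings $\Omega-x$ and $\Omega'$ both contain $0$, so they are nested.

By \eqref{eq:stable}, at most a proportion $0.36$ of $\Omega-x$ lies to the left of $0$. If $\Omega'\subseteq\Omega-x$, comparing the areas to the left of $0$ gives $\frac23|\Omega'|\le0.36|\Omega|$. If $\Omega-x\subseteq\Omega'$, comparing the areas to the right gives $0.64|\Omega|\le\frac13|\Omega'|$. Both are impossible, because $|\Omega|$ and $|\Omega'|$ differ by a factor of less than $3/2$. This proves \eqref{eq:class}.
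\end{proof}

\subsection{Concluding the proofs}

\begin{proof}[Proof of Theorem \ref{thm:area} assuming Theorem \ref{thm:qc} and Lemma \ref{lem:small}]
Suppose that $\tau_R(F_\phi)\le\ell<\tau(F_\phi)$. Then the component of $0$ in $\{F_\phi\le\ell\}$ is bounded and reaches $\partial B(R)$. By Zoretti's theorem it is surrounded by a Jordan curve in $\{F_\phi>\ell\}$, whose diameter is at least $R$. By Proposition \ref{prop:holes} this has probability $o(1)$. Lemma \ref{lem:small}(1) now gives
\begin{equation}\label{eq:model}
\Pb(\tau(F_\phi)\le\ell)\to\theta(\ell)\qquad\text{for every }\ell>0.
\end{equation}

A point $x_0$ lies in $\Gc_\ell(f)$ if and only if $\tau(f_{x_0})\le\ell$. Fix $0<\epsilon<\ell$. Bound the indicator of $\{\tau\le\ell\}$ from below and from above by piecewise linear functions of $\tau$, which decrease from $1$ to $0$ on $[\ell-\epsilon,\ell]$ and on $[\ell,\ell+\epsilon]$ respectively. By Lemma \ref{lem:derand}(2) and \eqref{eq:model},
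\[
\theta(\ell-\epsilon)-o(1)\le\frac{|\Gc_\ell(f)\cap B|}{|B|}\le\theta(\ell+\epsilon)+o(1),
\]
uniformly in $f$ and $B$. The theorem follows from the continuity of $\theta$. For its last assertion, let the radius of $B$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ARW}]
Restrict to the $n\in S'$ that satisfy \eqref{eq:generic}. The $|a_\lambda|^2$ are exponential with mean $1$. So $\max|a_\lambda|\le N^{\epsilon/2}$ outside an event of probability at most $Ne^{-N^\epsilon}$. As $(\log\log n)^2\le N^{\epsilon/2}$ for large $n$, Theorem \ref{thm:transition} gives (1).

Order the points of $\Ec_n$ with argument in $[0,\pi)$ by their argument, and apply Kolmogorov's maximal inequality. With probability $1-O(N^{-1/2})$, the sum of $|a_\lambda|^2-1$ over any arc is $O(N^{3/4})$. On this event $\|T_n\|_2=1+o(1)$, and \eqref{eq:generic} gives $\disc(T_n/\|T_n\|_2)\le(\log n)^{-1/20}$. Part (2) follows from Theorem \ref{thm:area}, since $\Gc_\ell$ increases with $\ell$ and $\theta$ is continuous.
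\end{proof}

\section{Proof of Theorem \ref{thm:qc}: bounds for long quasi-correlations}\label{sec:arith}

We work with $n\in S\cap(X,2X]$. By Landau's theorem we may discard $o(X/\sqrt L)$ of these, and ``almost all'' will have this meaning.

\subsection{Preliminary results}

Let $\Omega_1(n;t)$ be the number of prime factors $p\le t$ of $n$ with $p\equiv1\pmod4$, counted with multiplicity.

\begin{lemma}\label{lem:anatomy}
Almost all $n$ have no square divisor exceeding $L^2$, and satisfy
\begin{equation}\label{eq:anatomy}
\Omega_1(n;t)\le0.52\log\log t\qquad\text{for all }t\ge y.
\end{equation}
\end{lemma}

\begin{proof}
The first condition excludes $O(X/L)$ integers. For the second we use the standard bound
\[
\sum_{n\le x}g(n)\ll\frac x{\log x}\sum_{n\le x}\frac{g(n)}n,
\]
valid for multiplicative $g$ with $0\le g(p^k)\le(3/2)^k$ \cite[Theorem III.3.5]{Te}. Take $g(n)=\mathbf 1_S(n)z^{\Omega_1(n;t)}$ with $z=1.04$. By Mertens' theorem in progressions,
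\[
\sum_{n\le2X}g(n)\ll XL^{-1/2}(\log t)^{(z-1)/2}.
\]
If \eqref{eq:anatomy} fails, then $\Omega_1(n;\exp(e^j))\ge z(j-1)/2$ for some integer $j\ge\log\log y$. For a given $j$, the number of such $n$ is
\[
\ll XL^{-1/2}\exp\big(-j(z\log z-z+1)/2\big).
\]
As $z\log z-z+1>0$, the sum over $j$ is $o(X/\sqrt L)$.
\end{proof}

From now on $n$ satisfies the conclusions of Lemma \ref{lem:anatomy}. In particular the $q_j$ are distinct. We have $N_0\le4\cdot2^{\Omega_1(n;y)}$ and $N\le4\cdot2^{\Omega_1(n;2X)}$. Since $0.52\log2<0.361$ and $\log y=(\log L)^4$, this gives \eqref{eq:sizes}. Primes congruent to $3$ modulo $4$ divide $n$ to an even power, so $n_0\le2L^2y^{\Omega_1(n;y)}$. Using also $0.52\log3<0.572$, we obtain
\begin{equation}\label{eq:n0}
\log n_0\le(\log L)^5,\qquad\nu\le\log L,\qquad3^\nu\le L^{0.572}.
\end{equation}

\begin{lemma}\label{lem:quadratic}
Let $Q$ be a complex polynomial of degree at most two whose largest coefficient has modulus $a>0$. There are two points of the unit circle such that, for $0<\delta\le1$, we have $|Q(z)|\ge a\delta^2/8$ whenever $|z|=1$ and $z$ is at distance at least $\delta$ from both.
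\end{lemma}

\begin{proof}
Write $Q(z)=a_0\prod_i(z-\zeta_i)$. Then $|a_0|\prod_i\max(1,|\zeta_i|)\ge a/2$. For $|z|=1$ and $\zeta\ne0$ we have $|z-\zeta|\ge\frac12\max(1,|\zeta|)\,\big|z-\zeta/|\zeta|\big|$. Take the points $\zeta_i/|\zeta_i|$ for the non-zero roots, adding arbitrary points if there are fewer than two.
\end{proof}

The next lemma is the algebraic content of Theorem \ref{thm:qc}(b). For a Laurent polynomial $P=\sum_eP_eZ^e$ in $Z_1,\dots,Z_\nu$ over $\Z[i]$, put $P^*=\sum_e\overline{P_e}Z^{-e}$. Then $P^*(z)=\overline{P(z)}$ when all $|z_j|=1$.

\begin{lemma}\label{lem:algebra}
Let $P$ and $P'$ be non-zero polynomials over $\Z[i]$ of degree at most one in each variable. Suppose that $P^*P'=PP'^*$, and that $1+i$ does not divide $P(1,\dots,1)$. Then $P'$ is a constant multiple of $P$.
\end{lemma}

\begin{proof}
The ring of Laurent polynomials over $\Z[i]$ has unique factorisation. Write $P=AU$ and $P'=AU'$ with $U$ and $U'$ coprime. Then $U^*U'=UU'^*$, so $U$ divides $U^*$. Applying $*$, we see that $U^*$ also divides $U$. Hence there are a unit $\varepsilon\in\Z[i]$ and a vector $J\in\Z^\nu$ with
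\[
U^*=\varepsilon Z^{-J}U,\qquad U'^*=\varepsilon Z^{-J}U'.
\]
In particular $\overline{U_e}=\varepsilon U_{J-e}$, so $U_e\equiv U_{J-e}\pmod{1+i}$. The sum of the $U_e$ divides $P(1,\dots,1)$, and so is not divisible by $1+i$. The involution $e\mapsto J-e$ must therefore have a fixed point, which means that $J/2\in\Z^\nu$.

Define the width of a Laurent polynomial in $Z_j$ to be the difference between the largest and smallest exponents of $Z_j$ in it. Widths add under multiplication, so those of $U$ and $U'$ are at most one. They are also even, because the exponents are symmetric about the integer point $J/2$. So all widths vanish, and both $U$ and $U'$ are constant multiples of $Z^{J/2}$.
\end{proof}

\subsection{Polynomials in the angles of the large prime factors}

Put $z_j=\pi_j/\overline{\pi_j}$. Let $\Cc$ be the set of Gaussian integers of the form
\[
\sum_{\alpha\in\Ec_{n_0}}k_\alpha\alpha+\sum_{\alpha,\alpha'\in\Ec_{n_0}}k_{\alpha,\alpha'}\,\overline\alpha\alpha',
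\]
with integers $k_\alpha$ and $k_{\alpha,\alpha'}$ of absolute value at most $L^{11}$. By a \emph{$\Cc$-polynomial} we mean a non-zero polynomial with coefficients in $\Cc$ and of degree at most two in each variable.

\begin{proposition}\label{prop:poly}
For almost all $n$, every $\Cc$-polynomial $Q$ in $\nu$ variables with $l$ monomials satisfies
\[
|Q(z_1,\dots,z_\nu)|\ge\exp\big(-125\,l(\log L)^5\big).
\]
\end{proposition}

\begin{proof}
Let $Y=L^{25N_0^2}$, which depends only on $n_0$ and $X$. We have $|\Cc|\le(3L^{11})^{2N_0^2}\le Y/L$. So, for $t\le\nu$, the number of $\Cc$-polynomials in $t$ variables with $l$ monomials is at most $(3^t|\Cc|)^l\le Y^l$.

The primes $q_t$ are large compared with these counts. By \eqref{eq:anatomy},
\[
3^tN_0^2\le16\cdot4^{\Omega_1(n;q_t)}\le16(\log q_t)^{0.73}.
\]
Also $\log L\le(\log q_t)^{1/4}$, because $q_t>y$. Hence $4\cdot3^t\log Y\le1600(\log q_t)^{0.98}$, and so
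\begin{equation}\label{eq:qlarge}
q_t\ge Y^{4\cdot3^t}.
\end{equation}

Say that step $t$ \emph{succeeds} if, for all $l$, every $\Cc$-polynomial in $t$ variables with $l$ monomials satisfies $|Q(z_1,\dots,z_t)|\ge Y^{-5lt}$. Step $0$ succeeds, since a non-zero Gaussian integer has modulus at least one. If step $\nu$ succeeds, the stated bound follows from \eqref{eq:sizes} and \eqref{eq:n0}. It remains to count the $n$ for which some step fails.

Let $t$ be the first step that fails, and put $d=n_0q_1\cdots q_{t-1}$. The integer $d$ determines $t$, $n_0$ and $z_1,\dots,z_{t-1}$. Let $Q$ be a $\Cc$-polynomial in $t$ variables with $l$ monomials, and regard $Q(z_1,\dots,z_{t-1},Z)$ as a polynomial in $Z$. Since step $t-1$ succeeds, one of its coefficients has modulus at least $Y^{-5l(t-1)}$. Apply Lemma \ref{lem:quadratic} with $\delta=Y^{-2l}$. It shows that $Q$ can violate step $t$ only if $\pi_t$ lies in one of $O(1)$ sectors of angle $O(Y^{-2l})$, determined by $d$ and $Q$.

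A sector of angle $\delta$ and radius $r\ge1$ contains $O(\delta r^2+r)$ Gaussian integers. Summing over dyadic radii, for $q_0\ge1$ the sum of $|\pi|^{-2}$ over the Gaussian integers $\pi$ in such a sector with $q_0\le|\pi|^2\le2X$ is $O(\delta L+q_0^{-1/2})$. By \eqref{eq:qlarge}, for a given $d$ the sum of $1/q_t$ over all the primes that can cause a failure is therefore
\[
\ll\sum_{l=1}^{3^t}Y^l\big(Y^{-2l}L+Y^{-2\cdot3^t}\big)\ll\frac LY\le L^{-3}.
\]
As $dq_t$ divides $n$, the number of $n$ with a failing step is
\[
\ll\sum_{d\le2X}\frac Xd\,L^{-3}\ll XL^{-2}=o(X/\sqrt L).\qedhere
\]
\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{thm:qc}]
Let $S'$ consist of the large $n$ that satisfy the conclusions of Lemma \ref{lem:anatomy} and Proposition \ref{prop:poly}. We have already checked \eqref{eq:sizes}. For admissible $m$ define
\[
P_m(Z)=\sum_Ib_I\prod_{j\in I}Z_j,\qquad b_I=\sum_{\alpha\in\Ec_{n_0}}m_{\alpha\eta_I}\,\alpha=\frac{\sigma_I(m)}{\eta_I}.
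\]
The coefficients of $P_m$ lie in $\Cc$, and its monomials are indexed by $\supp m$. With $z=(z_1,\dots,z_\nu)$ we have
\[
\sigma(m)=\eta_\varnothing P_m(z),\qquad|\eta_\varnothing|^2=n/n_0.
\]
Part (a) now follows from Proposition \ref{prop:poly} and \eqref{eq:n0}.

For (b), put
\[
Q=Z_1\cdots Z_\nu\,\big(P_m^*P_{m'}-P_mP_{m'}^*\big),
\]
so that $|\det(\sigma(m),\sigma(m'))|=n|Q(z)|/(2n_0)$. The polynomial $Q$ has degree at most two in each variable. Its coefficients are integer combinations of the products $\overline\alpha\alpha'$, with multipliers of size at most $2^{\nu+1}H^2\le L^{11}$. It has at most $3^\nu\le L^{0.572}$ monomials. If $Q\ne0$, then Proposition \ref{prop:poly} and \eqref{eq:n0} give $|\det(\sigma(m),\sigma(m'))|\ge n\exp(-L^{0.58})$, contrary to the hypothesis. So $Q=0$.

Let $2^a$ exactly divide $n$. The polynomials $P=P_m/(1+i)^a$ and $P'=P_{m'}/(1+i)^a$ have coefficients in $\Z[i]$ and satisfy $P^*P'=PP'^*$. Moreover,
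\[
P(1,\dots,1)\equiv\sum_\lambda m_\lambda\equiv1\pmod{1+i}.
\]
By Lemma \ref{lem:algebra}, $P'$ is either zero or a non-zero constant multiple of $P$. This is (b).
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:small}: Gaussian comparison at small scales}\label{apx}

We use standard facts about smooth Gaussian fields, for which see \cite{AT}. We also use the following theorem of Zaitsev \cite[Theorem 1.1]{Za}, stated as a coupling by means of Strassen's theorem.

\begin{theorem}[Zaitsev]\label{thm:Zaitsev}
Let $V$ be a finite sum of independent centred random vectors in $\R^d$, each of norm at most $M$. For each $\delta>0$ one can couple $V$ with a centred Gaussian vector $V'$ of the same covariance so that
\[
\Pb(|V-V'|>\delta)\le Cd^{5/2}\exp\Big(-\frac{\delta}{Cd^{5/2}M}\Big),
\]
where $C$ is an absolute constant.
\end{theorem}

Write $\mathcal A(r)$ for the annulus $\{r\le|x|\le2r\}$. A path that crosses it also crosses one of four rectangles of size $0.4r\times2.8r$ in the short direction. So \eqref{eq:MRV} gives, for $\ell>0$,
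\begin{equation}\label{eq:annulus}
\Pb\big(\{\Psi\ge\ell\}\text{ crosses }\mathcal A(r)\big)\ll e^{-c\sqrt{\log r}}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:small}]
\emph{Step 1: continuity of $\theta$.} Fix $r$ and $\ell$. Almost surely $\Psi(0)\ne\ell$ and, by Bulinskaya's lemma, $\ell$ is a regular value of $\Psi$ and of its restriction to $\partial B(r)$. A small change of level then does not affect whether $0$ is joined to $\partial B(r)$. So $\tau_r(\Psi)$ has no atoms, and $\theta_r(\ell):=\Pb(\tau_r(\Psi)\le\ell)$ is continuous in $\ell$.

Let $\ell\ge\ell_0>0$. By Zoretti's theorem, $\theta_r(\ell)-\theta(\ell)$ is at most the probability that $\{\Psi>\ell_0\}$ contains a Jordan curve that surrounds $0$ and leaves $B(r)$. If the largest distance from $0$ on such a curve lies in $[2^k,2^{k+1})$, then the curve crosses one of $O(1)$ translates of $\mathcal A(2^{k-2})$. The bound \eqref{eq:annulus} is summable over $k$. So $\theta_r\to\theta$ uniformly on $[\ell_0,\infty)$, and $\theta$ is continuous on $(0,\infty)$.

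\smallskip
\emph{Step 2: a Gaussian field close to $F_\phi$.} Let $\Psi_f$ be the centred stationary Gaussian field with the same covariance as $F_\phi$, namely
\[
\Gamma(x)=\sum_\lambda|c_\lambda|^2\exp(i\langle\lambda,x\rangle/\sqrt n).
\]
By Koksma's inequality, $\Gamma(x)=J_0(|x|)+O(|x|L^{-\kappa})$. Hence
\begin{equation}\label{eq:decay}
|\Gamma(x)|\ll(1+|x|)^{-1/2}\qquad\text{for }|x|\le2R.
\end{equation}
All partial derivatives of $\Psi_f$ have variance at most one. So $\Psi_f\to\Psi$ in law, for the topology of locally uniform convergence.

We claim that, for fixed $\epsilon>0$, there is a coupling with
\begin{equation}\label{eq:coupling}
\Pb\Big(\sup_{B(R)}|F_\phi-\Psi_f|>\epsilon\Big)\ll e^{-R}.
\end{equation}
By Hoeffding's inequality and \eqref{eq:weights}, a first derivative of $F_\phi$ at a given point exceeds $R/4$ in modulus with probability at most $2\exp(-R^2/(32N_0))$. The second derivatives are bounded by $\sqrt N\le L$. A union bound over an $L^{-1}$-net shows that $|\nabla F_\phi|\le R$ on $B(R)$, outside an event of probability $O(e^{-R})$. The same holds for $\Psi_f$, by the Borell--TIS inequality on unit discs.

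Now take an $R^{-2}$-net of $B(R)$ with $d\ll R^6$ points. Apply Theorem \ref{thm:Zaitsev} to the vector of values of $F_\phi$ on this net, with $\delta=\epsilon/2$ and $M=\sqrt d\max_Iw_I$. By \eqref{eq:weights}, $d^{5/2}M\ll R^{18}N_0R^{-50}\le R^{-30}$. Extending the resulting coupling from the vectors to the fields gives \eqref{eq:coupling}.

\smallskip
\emph{Step 3: long paths for $\Psi_f$.} We show that, for fixed $\ell>0$ and large $n$,
\begin{equation}\label{eq:arm}
\Pb\big(\{\Psi_f>\ell\}\text{ joins $B(1)$ to }\partial B(r)\big)\ll\exp(-cr^{1/10}),\qquad1\le r\le R,
\end{equation}
where $c=c(\ell)>0$. Let $K$ and $r_0$ be large constants, and put
\[
K_j=K^{2^j},\qquad r_{j+1}=K_jr_j,\qquad\ell_j=\ell(1-2^{-j-1}).
\]
Let $p_j$ be the probability that $\{\Psi_f>\ell_j\}$ crosses $\mathcal A(r_j)$. We claim that, if $K$ is large in terms of $\ell$ and $2r_{j+1}\le R$, then
\begin{equation}\label{eq:step}
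p_j\le\frac1{100K_j^2}\quad\Longrightarrow\quad p_{j+1}\le\exp(-K_j^{2/5})\le\frac1{100K_{j+1}^2}.
\end{equation}

There are at most $50K_j^2$ translates of $\mathcal A(r_j)$ centred at points of $r_j\Z^2\cap B(3r_{j+1})$. Call a function $g$ \emph{good} if $\{g>\ell_j\}$ crosses none of them. Under the hypothesis of \eqref{eq:step}, $\Psi_f$ is good with probability at least $1/2$. If $g$ is good, every path in $\{g>\ell_j\}$ that meets $B(2r_{j+1})$ has diameter at most $4r_j$.

The field $\Psi_f$ is a linear image of a finite-dimensional standard Gaussian vector. Put $t=\sqrt2K_j^{1/5}$. By the Gaussian isoperimetric inequality, outside an event of probability at most $e^{-t^2/2}$ we can write $\Psi_f=g+h$, where $g$ is good and $h$ is the image of a vector of norm at most $t$.

Suppose that, in addition, a path in $\{\Psi_f>\ell_{j+1}\}$ crosses $\mathcal A(r_{j+1})$. For $1\le i\le J:=\lfloor K_j/10\rfloor$, it crosses the annulus
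\[
r_{j+1}+(10i-10)r_j\le|x|\le r_{j+1}+(10i-5)r_j.
\]
This annulus has width $5r_j$, so the path has a point $x_i$ in it with $g(x_i)\le\ell_j$. Then $h(x_i)>2^{-j-2}\ell$. Moreover, $|i-i'|\le|x_i-x_{i'}|\le2R$. By the Cauchy--Schwarz inequality and \eqref{eq:decay},
\[
2^{-j-2}\ell J\le\sum_ih(x_i)\le t\Big(\sum_{i,i'}\Gamma(x_i-x_{i'})\Big)^{1/2}\ll tJ^{3/4}.
\]
This says that $K_j^{1/20}\ll2^j/\ell$ with an absolute implied constant, which is false for every $j$ once $K$ is large. This proves \eqref{eq:step}.

Having fixed $K$, use \eqref{eq:annulus} at level $\ell/4$ and the convergence $\Psi_f\to\Psi$ to choose $r_0$ so that $p_0\le1/(100K^2)$ for large $n$. Then \eqref{eq:step} applies inductively. The bound \eqref{eq:arm} is trivial for $r<2r_1$. For $2r_1\le r\le R$, choose $j$ with $2r_{j+1}\le r<2r_{j+2}=2r_0K_j^4/K$. The probability in \eqref{eq:arm} is then at most $p_{j+1}$, and $K_j\gg r^{1/4}$. This proves \eqref{eq:arm}.

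\smallskip
\emph{Step 4: conclusion.} A component of diameter at least $R$ that meets $B(x,1)$ joins it to $\partial B(x,R/3)$. Cover $B(101\rho)$ by $O(\rho^2)$ unit discs. Use stationarity, \eqref{eq:coupling} with $\epsilon=\ell/2$, and \eqref{eq:arm} at level $\ell/2$. The probability in part (2) is then
\[
\ll\rho^2\exp(-cR^{1/10})=\exp\big(2L^\beta-cL^{2\beta}\big)\to0.
\]

For part (1), fix a large $r$ and suppose that $\tau_r(\Psi_f)\le\ell<\tau_R(\Psi_f)$. By Zoretti's theorem, $\{\Psi_f>\ell\}\cap B(R)$ contains a Jordan curve that surrounds $0$ and leaves $B(r)$. Let $w\in\Z^2$ be within distance $1$ of the point of this curve farthest from $0$. Then the curve joins $B(w,1)$ to $\partial B(w,|w|/2)$. By \eqref{eq:arm},
\[
\Pb\big(\tau_r(\Psi_f)\le\ell<\tau_R(\Psi_f)\big)\ll\sum_{w\in\Z^2,\ |w|\ge r-1}\exp(-c|w|^{1/10}),
\]
which tends to zero as $r\to\infty$, uniformly for large $n$. For fixed $r$ we have $\Pb(\tau_r(\Psi_f)\le\ell)\to\theta_r(\ell)$, because $\tau_r(\Psi)$ has no atoms. Hence $\Pb(\tau_R(\Psi_f)\le\ell)\to\theta(\ell)$ for every $\ell>0$.

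Finally, \eqref{eq:coupling} places $\Pb(\tau_R(F_\phi)\le\ell)$ between $\theta(\ell-\epsilon)-o(1)$ and $\theta(\ell+\epsilon)+o(1)$, for every $0<\epsilon<\ell$. Part (1) follows from Step 1.
\end{proof}

\end{document}
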